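\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Example}[thm]{Example}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newenvironment{example}{\begin{Example}\rm}{\end{Example}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}%
  {\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\fin}{\nopagebreak\hspace*{\fill}$\Box$}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cA}{{\cal A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
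\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\evol}{evol}
\newcommand{\cconv}{\overline{\conv}}
\begin{document}
\begin{center}
{\Large\bf Smooth vectors and disintegration for\\[2mm]
unitary representations of nuclear Lie groups}\vspace{4mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}\noindent
Let $G$ be a regular Lie group modelled on a nuclear locally convex space.
We prove that every continuous unitary representation of~$G$ has a dense
space of smooth vectors. This extends G\aa{}rding's theorem to a class which
contains the groups $C^\infty_c(M,K)$ of Lie group-valued test functions,
diffeomorphism groups, and their central extensions by the circle.
As a consequence, if $G$ is separable, then its continuous unitary
representations on separable Hilbert spaces are direct integrals of
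continuous irreducible ones. Continuous projective unitary representations
are automatically smooth as well.
Among Fr\'{e}chet spaces, the nuclear ones are precisely the modelling spaces
for which G\aa{}rding's theorem always holds.
In the proof, random products of group elements take the place of
convolution with test functions.\vspace{3mm}
\end{abstract}
{\footnotesize {\em Classification}:
22E66, 22E65 (primary); 22A25, 43A35, 46A11, 47B10, 60B15.}

\section{Introduction}
The main purpose of this article is to prove G\aa{}rding's theorem on the
density of smooth vectors for Lie groups modelled on nuclear spaces,
such as spaces of test functions. We also apply it to the decomposition of
representations, and show that the hypothesis of nuclearity is sharp.\\[3mm]
{\bf Test functions and smooth vectors.}
Let $\pi$ be a unitary representation of a Lie group~$G$ on a complex Hilbert
space~$\cH$. We call $\pi$ \emph{continuous} if all orbit maps
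$g\mapsto\pi(g)v$ are continuous. A vector~$v$ is \emph{smooth}
(resp., a \emph{$C^k$-vector}) if its orbit map is smooth (resp., $C^k$),
and $\pi$ is \emph{smooth} if the space $\cH^\infty$ of smooth vectors is dense.
In this case, the Lie algebra acts on~$\cH^\infty$, which is a common invariant
core for the generators of all one-parameter groups
(cf.\ \cite[Theorem~VIII.10]{RaS}).

If $G$ is finite-dimensional, with left Haar measure~$\lambda_G$,
then the convolution algebra $C^\infty_c(G)$ acts on~$\cH$ via
\[
\pi(\gamma)v:=\int_G\gamma(g)\,\pi(g)v\,d\lambda_G(g)\,.
\]
Birth and Gl\"{o}ckner \cite{BaG} determined when convolution of test functions
is continuous, and Gl\"{o}ckner \cite{Glo} determined when it admits the
stronger ``product estimates''. The role of this algebra in representation
theory rests on the fact that $\pi(\gamma)v$ is always smooth.
Taking $\gamma\geq 0$ with integral~$1$ and small support, one obtains
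G\aa{}rding's theorem~\cite{Gar}:\\[4mm]
{\bf Theorem A.} \emph{Let $\pi$ be a continuous unitary representation of a
finite-dimensional Lie group~$G$. For each $v\in\cH$ and each identity
neighbourhood $V\sub G$, the closed convex hull $\cconv\,\pi(V)v$ contains a
smooth vector. In particular, $\pi$ is smooth.}\\[4mm]
{\bf Infinite-dimensional groups.}
Spaces of vector-valued test functions are also the modelling spaces of
many Lie groups. We work in the following setting.
\begin{numba}\label{setting}
Let $G$ be a Lie group modelled on a locally convex space, with Lie algebra~$\g$.
Assume that $G$ is \emph{regular} in the sense of Milnor~\cite{Mil}.
Thus each smooth curve $\gamma\colon[0,1]\to\g$ is the left logarithmic
derivative $\eta^{-1}\eta'$ of a unique smooth curve $\eta\colon[0,1]\to G$ with
$\eta(0)=e$, and the map
\[
\evol\colon C^\infty([0,1],\g)\to G\,,\quad\gamma\mapsto\eta(1)
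\]
is smooth. Let $\pi$ be a continuous unitary representation of~$G$ on~$\cH$.
\end{numba}
Examples with nuclear~$\g$ are the groups $C^\infty_c(M,K)$ and $\Diff_c(M)$,
for a $\sigma$-compact finite-dimensional manifold~$M$ and a finite-dimensional
Lie group~$K$. Further examples are gauge groups over compact manifolds,
the groups of symplectic or volume-preserving diffeomorphisms of a compact
manifold, the Virasoro group, and direct limits of ascending sequences of
finite-dimensional Lie groups (see \cite{Mil}, \cite{Ne1}, \cite{GaN}).

An infinite-dimensional Lie group has neither a Haar measure nor non-zero test
functions, and Theorem~A can fail. Belti\c{t}\u{a} and Neeb~\cite{BaN} found
a representation of the additive group of a Hilbert space without non-zero
smooth vectors; see \cite{Ne2} for the general theory and more examples.
Smoothness is therefore usually imposed as a hypothesis (as in~\cite{JaN}).
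It has been proved in special situations, of which the following are closest
to our work.
\begin{itemize}
\item
For additive groups of nuclear spaces and the associated Heisenberg groups,
one can use the Bochner--Minlos theorem (see \cite{GaV},~\cite{Heg}).
\item
Danilenko~\cite{Dan} treated countable direct limits of finite-dimensional groups.
\item
Shimomura~\cite{Shi} used Shavgulidze's quasi-invariant measures to treat
representations of diffeomorphism groups which extend to
$C^k$-diffeomorphisms for some finite~$k$.
\item
Zellner~\cite{Zel} treated positive energy representations of
oscillator groups, of double extensions of loop groups, and of the Virasoro group.
\end{itemize}
Each of these arguments uses the particular structure of the group
or of the representation.\\[3mm]
{\bf Plan of the article and main results.}
Section~\ref{secprel} fixes notation.
In Section~\ref{secprod}, we show that a product of $N$ factors of size
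$N^{-1/2}$, with random signs, is likely to stay near the identity.
Section~\ref{secnorm} discusses norms on spaces of differentiable vectors.
In Section~\ref{secB}, these tools yield our main result.
We call a locally convex space \emph{hilbertian} if its topology can be defined
by seminorms which come from positive semidefinite bilinear forms.\\[4mm]
{\bf Theorem B.} \emph{Let $G$ and $\pi$ be as in} \ref{setting}.
\emph{Let $v\in\cH$, and let $V\sub G$ be an identity neighbourhood.}
\begin{itemize}
\item[(a)]
\emph{If $\g$ is nuclear, then $\cconv\,\pi(V)v$ contains a smooth vector.
In particular, every continuous unitary representation of~$G$ is smooth.}
\item[(b)]
\emph{If $\g$ is hilbertian, then $\cconv\,\pi(V)v$ contains a $C^1$-vector.}
\end{itemize}
No metrizability or separability is assumed. In Section~\ref{secC}, we deduce
a non-commutative version of the Bochner--Minlos theorem.
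For locally compact groups, the corresponding result is due to Mautner
(see \cite{Dix}); for states on nuclear $*$-algebras, compare~\cite{BaY}.\\[4mm]
{\bf Theorem C.} \emph{Let $G$ and $\pi$ be as in} \ref{setting}.
\emph{If $\g$ is nuclear and both $G$ and $\cH$ are separable,
then $\pi$ is a direct integral
\[
\pi\cong\int_Z^\oplus\pi_z\,d\nu(z)
\]
of irreducible unitary representations~$\pi_z$ of~$G$
which are continuous, and hence smooth.}\\[4mm]
Section~\ref{secD} contains a converse to Theorem~B\,(a).\\[4mm]
{\bf Theorem D.} \emph{For a Fr\'{e}chet space~$E$, the following are equivalent}:
\begin{itemize}
\item[(a)] \emph{$E$ is nuclear.}
\item[(b)] \emph{All continuous unitary representations of all regular Lie groups
modelled on~$E$ are smooth.}
\item[(c)] \emph{Every continuous unitary representation of $(E,+)$ on a non-zero
Hilbert space has a non-zero $C^2$-vector.}
\end{itemize}
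In the last section, we show that continuous projective unitary representations
of regular Lie groups with nuclear Lie algebra are smooth.

The proof of Theorem~B gains one derivative at a time, and each step needs
a stronger seminorm on~$\g$. These seminorms need not have an upper bound,
since non-normable Fr\'{e}chet spaces lack the countable neighbourhood property
\cite[Proposition~3.1\,(a)]{Glo}. We pass to the limit using weak compactness
in~$\cH$ instead.
Several ideas are adapted from other contexts. The treatment of long products
follows the theory of rough paths~\cite{Lyo} and the non-commutative sewing
lemma~\cite{FPM}. Derivatives are bounded by means of the orthogonality of
martingale increments, as is customary for heat semigroups.
The separation argument in Section~\ref{secB} is modelled on the
Nikishin--Maurey factorization theory~\cite{Mau}, which covers Theorem~B\,(b)
for the additive group of a Hilbert space.

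\section{Preliminaries and basic estimates}\label{secprel}
\emph{Locally convex spaces.}
Locally convex spaces are real and Hausdorff. We write $P(E)$ for the set of
continuous seminorms on such a space~$E$, and $E_p$ for the completion of the
normed space $E/p^{-1}(0)$. Recall that $E$ is \emph{nuclear} if, for each
$p\in P(E)$, there are $q\in P(E)$ with $q\geq p$, numbers $c_j\geq0$ with
$\sum_{j\in\N} c_j\leq1$, linear functionals $\phi_j$ with $|\phi_j|\leq q$,
and vectors $e_j\in E_p$ of norm $\leq 1$, such that
\begin{equation}\label{nuc}
x+p^{-1}(0)=\sum_{j\in\N}c_j\phi_j(x)e_j\qquad\mbox{for all $x\in E$.}
\end{equation}
Every nuclear space is hilbertian (see \cite{Pi1}).\\[2.7mm]
\emph{Lie groups.}
A map between open subsets of locally convex spaces is~$C^k$ if its iterated
directional derivatives of order $\leq k$ exist and are jointly continuous
(see \cite{Mil}, \cite{GaN}). Up to the end of Section~\ref{secC},
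$G$ and $\pi$ are as in~\ref{setting}. By regularity, each $x\in\g$ generates a
smooth one-parameter group $t\mapsto\exp(tx)$.

We fix a diffeomorphism~$\kappa$ from an open, absolutely convex
$0$-neighbourhood $\Omega\sub\g$ onto an open subset of~$G$, such that
$\kappa(0)=e$ and $T_0\kappa=\mathrm{id}_\g$.
Seminorms on~$\g$ will always be chosen so large that their closed unit balls
lie in~$\Omega$. For $p\in P(\g)$ and $g\in G$, we put
\[
[g]_p:=p(\kappa^{-1}(g))\;\mbox{ if $g\in\kappa(\Omega)$},
\qquad [g]_p:=\infty\;\mbox{ otherwise.}
\]
\begin{la}\label{lip}
Let $Z$ be a manifold modelled on a locally convex space and $C\sub Z$ be compact.
Let $\Psi$ be a smooth $\g$-valued map on an open neighbourhood of
$C\times\{0\}$ in $Z\times\g$, with $\Psi(z,0)=0$ for all~$z$.
For each $p\in P(\g)$, there are a neighbourhood $Z_0$ of~$C$ and $q\in P(\g)$
such that $\Psi(z,x)$ is defined and $p(\Psi(z,x))\leq q(x)$ whenever
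$z\in Z_0$ and $q(x)\leq1$.
\end{la}
\begin{proof}
The partial differential $d_2\Psi(z,x;y)$ is continuous and vanishes for $y=0$.
As $C$ is compact, there are $Z_0$ and~$q$ such that it is defined and
$p(d_2\Psi(z,x;y))\leq1$ for $z\in Z_0$ and $q(x),q(y)\leq1$.
By linearity in~$y$, we get $p(d_2\Psi(z,x;y))\leq q(y)$.
Now apply the mean value inequality to $t\mapsto\Psi(z,tx)$.
\end{proof}
For $x\in\Omega$, let $\delta_x\colon[0,1]\to\g$ be the left logarithmic
derivative of $t\mapsto\kappa(tx)$.
\begin{la}\label{basic}
For each $p\in P(\g)$, there are a symmetric identity neighbourhood~$U$
and a continuous seminorm $q\geq p$ such that the following holds for all
$g\in U$, $s,t\in[0,1]$, $h>0$ and $x\in\g$ with $q(x)\leq1$:
\begin{itemize}
\item[\rm(a)] $p(\Ad(g)x)\leq q(x)$ and $[g\kappa(x)g^{-1}]_p\leq q(x)$.
\item[\rm(b)] $[\kappa(sx)^{-1}\kappa(tx)]_p\leq|t-s|\,q(x)$ and
$p(\delta_x(t))\leq q(x)$.
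\item[\rm(c)] Each of $\kappa(x)$ and $\kappa(x)^{-1}$ is a product of at most
$q(x)/h+1$ elements $a\in G$ with $[a]_p\leq h$.
\end{itemize}
\end{la}
\begin{proof}
Part (a) is immediate from Lemma~\ref{lip}. For (b), apply that lemma to
$\Psi(z,y):=\kappa^{-1}(\kappa(z)^{-1}\kappa(z+y))$, and take $z=sx$, $y=(t-s)x$.
This gives the first estimate, and the second follows by differentiation.
For (c), divide $[0,1]$ into $\lfloor q(x)/h\rfloor+1$ equal parts and use~(b).
\end{proof}

\section{Long products in regular Lie groups}\label{secprod}
Regularity gives direct control over products whose factors are very small.
\begin{la}\label{short}
For each identity neighbourhood $U\sub G$, there are $q\in P(\g)$ and $K\in\N$
with the following property. If $\tau_1,\ldots,\tau_n>0$ have sum $\leq1$
and $q(x_i)\leq\tau_i^K$ for all~$i$, then $\kappa(x_1)\cdots\kappa(x_n)\in U$.
\end{la}
\begin{proof}
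Since $\evol$ is continuous, there are $p\in P(\g)$ and $K\in\N$ such that
$\evol(\gamma)\in U$ whenever $p(\gamma^{(j)}(t))\leq1$ for all $t$ and all $j<K$.
Fix a smooth function $\theta\colon\R\to[0,1]$ which is $0$ near~$0$ and $1$ near~$1$.
Let $\gamma_x$ be the left logarithmic derivative of $t\mapsto\kappa(\theta(t)x)$.
By Lemma~\ref{lip}, there is $q$ such that
$p(\gamma_x^{(j)}(t))\leq q(x)$ for $t\in[0,1]$, $j<K$ and $q(x)\leq1$.

Put $t_i:=\tau_1+\cdots+\tau_i$ and
\[
\eta(t):=\kappa(x_1)\cdots\kappa(x_{i-1})\,
\kappa\big(\theta((t-t_{i-1})/\tau_i)\,x_i\big)\qquad\mbox{for $t\in[t_{i-1},t_i]$,}
\]
and let $\eta$ be constant on $[t_n,1]$. Then $\eta$ is smooth.
On $[t_{i-1},t_i]$, its left logarithmic derivative~$\gamma$ satisfies
$p(\gamma^{(j)}(t))\leq\tau_i^{-j-1}q(x_i)\leq1$ for $j<K$.
Hence $\eta(1)=\evol(\gamma)\in U$.
\end{proof}
To handle larger factors, we must exploit cancellation.
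Write $\mu(x,y):=\kappa^{-1}(\kappa(x)\kappa(y))$ for $x,y$ near~$0$.
Since $\mu(x,0)=\mu(0,x)=x$, the second order Taylor polynomial of~$\mu$ is
$x+y+b(x,y)$, with a continuous bilinear map $b\colon\g\times\g\to\g$.

Let $d\geq 2$. For $X=(X^1,\ldots,X^d)\in\g^d$ and $s>0$, put
\[
X(t):=\sum_{j=1}^dt^jX^j\qquad\mbox{and}\qquad\Delta_sX:=(s^jX^j)_{j=1}^d\,.
\]
Define $X\star Y\in\g^d$ by the requirement that $(X\star Y)(t)$ be the Taylor
polynomial of order~$d$ of $t\mapsto\mu(X(t),Y(t))$ at~$0$.
Then $\Delta_sX\star\Delta_sY=\Delta_s(X\star Y)$. By the Chain Rule,
\begin{equation}\label{chen}
(X\star Y)^j=X^j+Y^j+Q_j(X,Y)\,,
\end{equation}
where $Q_j$ is a continuous polynomial in the components of index~$<j$.
It does not depend on $d\geq j$, and
$Q_j(\Delta_sX,\Delta_sY)=s^jQ_j(X,Y)$. We have $Q_1=0$ and $Q_2(X,Y)=b(X^1,Y^1)$.
\begin{defn}
Let $N=2^m$ and $x_1,\ldots,x_N\in\g$. For $0\leq k\leq m$, split
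$\{1,\ldots,N\}$ into $2^k$ intervals of equal length, the
\emph{blocks of level~$k$}. A block~$I$ of level $<m$ has a left half~$I'$ and a
right half~$I''$. Define $X_I\in\g^d$ recursively by
\[
X_{\{i\}}:=(x_i,0,\ldots,0)\,,\qquad X_I:=X_{I'}\star X_{I''}\,.
\]
In particular,
\begin{equation}\label{first}
X^1_I=\sum_{i\in I}x_i\qquad\mbox{and}\qquad
X^2_I=\sum_{i,j\in I,\;i<j}b(x_i,x_j)\,.
\end{equation}
Set $\rho:=2^{-2/5}$. For $q\in P(\g)$, we call $(x_1,\ldots,x_N)$
\emph{$(q,d)$-small} if $q(X_I^j)\leq\rho^{jk}$ for all $j\leq d$,
all~$k$, and all blocks~$I$ of level~$k$.
\end{defn}
\begin{la}\label{extend}
For $d\geq3$ and $p\in P(\g)$, there is $q\in P(\g)$ such that every
$(q,d-1)$-small family is $(p,d)$-small.
\end{la}
\begin{proof}
Choose $q\geq p$ such that $p(Q_d(X,Y))\leq c:=1-2^{-1/5}$ whenever
$q(X^j),q(Y^j)\leq1$ for all $j<d$. Consider a $(q,d-1)$-small family.
By homogeneity, $p(Q_d(X_{J'},X_{J''}))\leq c\rho^{dl}$ for each block~$J$
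of level $l<m$. By (\ref{chen}), $X^d_I$ is the sum of these vectors over all
blocks $J\sub I$ of level $<m$. As $2\rho^d\leq2^{-1/5}$, we obtain
$p(X_I^d)\leq c\sum_{i\geq0}2^i\rho^{d(k+i)}\leq\rho^{dk}$
for $I$ of level~$k$.
\end{proof}
The point of the next result is that the seminorm does not depend on~$N$.
\begin{prop}\label{sew}
For each identity neighbourhood $U\sub G$, there is $q\in P(\g)$ such that
$\kappa(x_1)\cdots\kappa(x_N)\in U$ for every $(q,2)$-small family.
\end{prop}
\begin{proof}
Choose an identity neighbourhood $W$ with $WW\sub U$, and let $(r,K)$ be the data
provided by Lemma~\ref{short} for~$W$. By Lemma~\ref{basic}\,(a), there are a
symmetric identity neighbourhood $U_1\sub W$ and $p\in P(\g)$ such that
\begin{equation}\label{conj}
[c^{-1}fc]_r\leq[f]_p\qquad\mbox{whenever $c\in U_1$ and $[f]_p\leq1$.}
\end{equation}
Let $(r_1,K_1)$ be the data provided by Lemma~\ref{short} for~$U_1$.
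Choose $\ve>0$ with $\sum_{k\geq0}(\ve\rho^k)^{1/K_1}\leq1$, and put $d:=5K$.

The map
\[
\Psi(t,X,Y):=\kappa^{-1}\Big(\kappa\big((X\star Y)(t)\big)^{-1}\,
\kappa(X(t))\,\kappa(Y(t))\Big)
\]
is defined and smooth near $[0,1]\times\{0\}\times\{0\}$ in
$\R\times\g^d\times\g^d$, and $\Psi(t,0,0)=0$.
Hence there is a continuous seminorm $q\geq(d/\ve)r_1$ such that $\Psi$ is defined
and $p(\partial_t^d\Psi(t,X,Y))\leq1$ whenever $t\in[0,1]$ and
$q(X^j),q(Y^j)\leq 1$ for all~$j$. By definition of~$\star$, the $t$-derivatives
of~$\Psi$ of order $\leq d$ vanish at $t=0$. For $t,X,Y$ as before,
Taylor's formula therefore gives
\begin{equation}\label{taylor}
p(\Psi(t,X,Y))\leq t^d\,.
\end{equation}

By repeated use of Lemma~\ref{extend}, it suffices to prove the assertion for
$(q,d)$-small families. Given such a family, put $a_I:=\kappa(X_I(1))$.
For $I$ of level~$k$, we have $[a_I]_{r_1}\leq\ve\rho^k$. Thus, by choice of~$\ve$:
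\begin{itemize}
\item[$(*)$]
Every product of elements $a_I$ whose blocks have pairwise distinct levels
lies in~$U_1$.
\end{itemize}
For $I$ of level $k<m$, put $f_I:=a_I^{-1}a_{I'}a_{I''}$.
Applying (\ref{taylor}) with $t=\rho^{k+1}$, $X=\Delta_{1/t}X_{I'}$ and
$Y=\Delta_{1/t}X_{I''}$, we find that
\begin{equation}\label{error}
[f_I]_p\leq\rho^{d(k+1)}=(4^{-k-1})^K\,.
\end{equation}

Now write the ordered product $\prod_{i\in I}\kappa(x_i)$ as $a_IR_I$.
Then $R_I=e$ if $I$ has level~$m$, and otherwise
\[
R_I=f_I\cdot(a_{I''}^{-1}R_{I'}a_{I''})\cdot R_{I''}\,.
\]
By induction, $R_I$ is a product of conjugates $c^{-1}f_Jc$, one for each
block $J\sub I$ of level $<m$. Here each $c$ is a product of elements~$a_L$
whose blocks have pairwise distinct levels, all larger than the level of~$I$.
By $(*)$, (\ref{conj}) and (\ref{error}), a factor belonging to a block~$J$ of
level~$k$ satisfies $[c^{-1}f_Jc]_r\leq(4^{-k-1})^K$.
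As $\sum_{k\geq0}2^k4^{-k-1}\leq1$, Lemma~\ref{short} shows that $R_I\in W$.
Also $a_I\in U_1\sub W$. Taking $I=\{1,\ldots,N\}$ completes the proof.
\end{proof}
We need two consequences. The first will supply cut-off functions.
For $r\in P(\g)$ and $g\in G$, let
\[
\ell_r(g):=\inf\Big\{\sum_{i=1}^nr(x_i)\colon\;
g=\kappa(x_1)^{\pm1}\cdots\kappa(x_n)^{\pm1},\;x_i\in\Omega\Big\}\in[0,\infty]\,.
\]
Then $\ell_r(g^{-1})=\ell_r(g)\leq[g]_r$ and
$\ell_r(gg')\leq\ell_r(g)+\ell_r(g')$.
The following fact is a form of the local $\mu$-convexity studied in
\cite{Reg} and~\cite{Han}.
\begin{la}\label{length}
For each identity neighbourhood $U\sub G$, there is $r\in P(\g)$
such that $\ell_r(g)<3$ implies $g\in U$.
\end{la}
\begin{proof}
Take $q$ as in Proposition~\ref{sew}, and $p\geq q$ with
$q(b(x,y))\leq p(x)p(y)$. By (\ref{first}), a family of $N=2^m$ vectors with
$p(x_i)\leq1/N$ is $(q,2)$-small. Hence $U$ contains every product of at most~$N$
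elements~$a$ with $[a]_p\leq1/N$.
Let $q'$ correspond to~$p$ as in Lemma~\ref{basic}, and put $r:=6q'$.
If $\ell_r(g)<3$, then $g=\kappa(x_1)^{\pm1}\cdots\kappa(x_n)^{\pm1}$ with
$\sum_iq'(x_i)<\frac12$. By Lemma~\ref{basic}\,(c), $g$ is a product of at most
$N/2+n$ elements~$a$ with $[a]_p\leq1/N$. It remains to take $N\geq2n$.
\end{proof}
The second consequence concerns independent, uniformly distributed random signs
$\ve_i\in\{-1,1\}$. We use Bonami's inequality~\cite{Bon}: if $Y$ is a polynomial
of degree $\leq j$ in finitely many $\ve_i$, then
$\|Y\|_{L^a}\leq(a-1)^{j/2}\|Y\|_{L^2}$ for $a\geq2$.
By Minkowski's inequality in $L^{a/2}$, this remains valid for coefficients in a
Hilbert space.
\begin{prop}\label{random}
Assume that $\g$ is hilbertian. For each identity neighbourhood $U\sub G$,
there is $q\in P(\g)$ such that
\[
\PP\big(\kappa(\ve_1x_1)\cdots\kappa(\ve_nx_n)\in U\big)\geq\tfrac12
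\]
whenever $N$ is a power of~$2$, $n\leq N$ and $q(x_i)\leq N^{-1/2}$ for all~$i$.
\end{prop}
\begin{proof}
Appending zeros, we may assume that $n=N$. By Proposition~\ref{sew}, there is a
continuous Hilbert seminorm~$p$ such that $(p,2)$-small families have their
product in~$U$. Given $\delta>0$, choose $q$ with $p\leq\delta q$ and
$p(b(x,y))\leq\delta^2q(x)q(y)$. Form the $X_I$ for the family $(\ve_ix_i)$.
The $\ve_i$ are orthonormal, and so are the $\ve_i\ve_{i'}$ with $i<i'$.
For $I$ of level~$k$ and $j\in\{1,2\}$, we therefore deduce from (\ref{first}) that
$\EE\,p(X_I^j)^2\leq(\delta^22^{-k})^j$. Bonami's inequality gives
$\EE\,p(X^j_I)^{12/j}\leq11^6\delta^{12}2^{-6k}$, whence
\[
\PP\big(p(X_I^j)>\rho^{jk}\big)\leq11^6\delta^{12}2^{-6k}\rho^{-12k}
=11^6\delta^{12}2^{-6k/5}\,.
\]
There are $2^k$ blocks of level~$k$. So the family fails to be $(p,2)$-small with
probability at most $2\cdot11^6\delta^{12}\sum_{k\geq0}2^{-k/5}$.
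This is $\leq\frac12$ for small~$\delta$.
\end{proof}

\section{Spaces of differentiable vectors}\label{secnorm}
Let $\cH^1$ be the space of $C^1$-vectors. For $v\in\cH^1$, we write
$x\mapsto d\pi(x)v$ for the differential of the orbit map at~$e$.
Then $d\pi(x)v=A_xv$, where $A_x$ is the skew-adjoint generator of
$t\mapsto\pi(\exp(tx))$. For $x\in\Omega$, we have
\begin{equation}\label{ftc}
\pi(\kappa(x))v-v=\int_0^1\pi(\kappa(tx))\,d\pi(\delta_x(t))v\,dt\,.
\end{equation}
\begin{la}\label{C1}
Let $v\in\cH$, $q\in P(\g)$ and $C\geq0$. If
$\|\pi(\kappa(x))v-v\|\leq Cq(x)$ whenever $q(x)\leq1$, then $v\in\cH^1$.
\end{la}
\begin{proof}
For $x\in\g$, we have
$\limsup_{t\to0}\|\pi(\exp(tx))v-v\|/|t|\leq Cq(x)$.
By the spectral theorem and Fatou's lemma, $v$ lies in the domain of~$A_x$ and
$\|A_xv\|\leq Cq(x)$. If $\eta$ is any smooth curve with $\eta(0)=e$ and
$\eta'(0)=x$, then $[\exp(-tx)\eta(t)]_q=o(t)$. Hence
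$\|\pi(\eta(t))v-\pi(\exp(tx))v\|=o(t)$, and so $t\mapsto\pi(\eta(t))v$ has
derivative $A_xv$ at~$0$.
Taking $\eta(t)=\exp(tx)\exp(ty)$ and using the continuity of~$\pi$, we see that
$A_{x+y}v=A_xv+A_yv$. Thus $x\mapsto A_xv$ is continuous and linear.
The derivative of the orbit map along a tangent vector $g.x\in T_gG$ now exists and
equals $\pi(g)A_xv$, which is continuous in $(g,x)$.
\end{proof}
\begin{defn}
For $p\in P(\g)$ and $v\in\cH$, define $\|v\|_{n,p}\in[0,\infty]$ recursively
for $n\in\N_0$. Put $\|v\|_{0,p}:=\|v\|$ and
\[
\|v\|_{n+1,p}:=\max\Big\{\|v\|,\;\sup_{p(x)\leq1}\|d\pi(x)v\|_{n,p}\Big\}
\qquad\mbox{if $v\in\cH^1$,}
\]
and put $\|v\|_{n+1,p}:=\infty$ if $v\notin\cH^1$.
Let $\cD^n$ be the space of all~$v$ such that $\|v\|_{n,p}<\infty$ for some~$p$.
\end{defn}
Thus $\cD^0=\cH$ and $\cD^1=\cH^1$. If $\|v\|_{n,p}$ is finite, then it is the
largest of the norms, with respect to~$p$, of the multilinear maps
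\[
\omega_k(v)(x_1,\ldots,x_k):=d\pi(x_k)\cdots d\pi(x_1)v\,,\qquad0\leq k\leq n\,.
\]
Note that $\|.\|_{n,q}\leq\|.\|_{n,p}$ if $q\geq p$.
\begin{la}\label{norms}
Let $p\in P(\g)$ and $n\in\N_0$.
\begin{itemize}
\item[\rm(a)]
For each $C\geq 0$, the set $\{v\in\cH\colon\|v\|_{n,p}\leq C\}$ is convex and
weakly closed.
\item[\rm(b)]
If $U$ and $q$ are as in Lemma~{\rm\ref{basic}}, then
$\|\pi(g)v\|_{n,q}\leq\|v\|_{n,p}$ for all $g\in U$ and $v\in\cH$.
\item[\rm(c)]
Every $v\in\bigcap_{k\in\N}\cD^k$ is a smooth vector.
\end{itemize}
\end{la}
\begin{proof}
(a) Convexity is clear, so it suffices to prove closedness in norm.
We use induction, the case $n=0$ being trivial.
Let $v_i\to v$ and $\|v_i\|_{n+1,p}\leq C$. With $q$ as in Lemma~\ref{basic},
formula (\ref{ftc}) gives $\|\pi(\kappa(x))v_i-v_i\|\leq Cq(x)$ for $q(x)\leq1$.
This estimate passes to~$v$, whence $v\in\cH^1$ by Lemma~\ref{C1}.
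If $p(x)\leq1$, then the sequence $A_xv_i$ is bounded. It converges weakly to $A_xv$,
as the graph of~$A_x$ is weakly closed. By induction, $\|A_xv\|_{n,p}\leq C$.

(b) The space $\cH^1$ is invariant, and
$d\pi(x)\pi(g)v=\pi(g)\,d\pi(\Ad(g^{-1})x)v$.
The assertion follows by induction from Lemma~\ref{basic}\,(a).

(c) (Cf.\ \cite{Ne2}.) The maps $f_k\colon G\times\g^k\to\cH$,
$f_k(g,x):=\pi(g)\omega_k(v)(x)$ are continuous.
The derivative of~$f_k$ along $g.y\in T_gG$ is $f_{k+1}(g,x,y)$.
Its derivative in the variable~$x_i$ in the direction~$y$ is $f_k$ with $x_i$
replaced by~$y$. Hence, if all $f_k$ are~$C^m$, then all of them are $C^{m+1}$.
So the orbit map~$f_0$ is smooth.
\end{proof}
Nuclearity allows us to compare these norms with Hilbert norms.
\begin{la}\label{hilb}
Assume that $\g$ is nuclear or $n=0$. For each $p\in P(\g)$, there are
$q\geq p$ in $P(\g)$ and a pre-Hilbert norm $\|.\|_*$ on the space
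$\{v\in\cH\colon\|v\|_{n,p}<\infty\}$ such that
\[
\|v\|_{n,q}\leq\|v\|_*\leq\sqrt{n+1}\,\|v\|_{n,p}\,.
\]
\end{la}
\begin{proof}
The case $n=0$ is trivial. Otherwise, take $q$, $c_j$ and $e_j$ as in~(\ref{nuc}).
If $\|v\|_{n,p}<\infty$ and $k\leq n$, then $\omega_k(v)$ induces a multilinear map on
$(\g_p)^k$ of norm $\leq\|v\|_{n,p}$. Put
\[
\|v\|_*^2:=\|v\|^2+\sum_{k=1}^n\;\sum_{j_1,\ldots,j_k}c_{j_1}\cdots c_{j_k}
\|\omega_k(v)(e_{j_1},\ldots,e_{j_k})\|^2\,.
\]
The upper bound is clear. For the lower bound, expand each argument of
$\omega_k(v)(x_1,\ldots,x_k)$ as in (\ref{nuc}) and apply the Cauchy--Schwarz
inequality, using $\sum_jc_j\leq1$.
\end{proof}

\section{Proof of Theorem~B}\label{secB}
The central step is the gain of one derivative.
\begin{prop}\label{gain}
Let $n\in\N_0$. Assume that $\g$ is nuclear, or that $n=0$ and $\g$ is hilbertian.
Then $\cconv\,\pi(V)v$ meets $\cD^{n+1}$, for each $v\in\cD^n$ and each identity
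neighbourhood $V\sub G$.
\end{prop}
\begin{proof}
We may assume that $\|v\|_{n,p_0}\leq1$ for some~$p_0$. Put $B:=\sqrt{n+1}$.
We apply Lemma~\ref{norms}\,(b), then Lemma~\ref{hilb}, and then
Lemma~\ref{norms}\,(b) again. This provides continuous seminorms
$p_1\leq p_2\leq p_3$, a pre-Hilbert norm $\|.\|_*$ on
${\cal K}:=\{y\in\cH\colon\|y\|_{n,p_1}<\infty\}$, and an identity neighbourhood
$W\sub V$ such that, for all $g\in W$ and $y\in{\cal K}$,
\begin{equation}\label{transfer}
\pi(g)v\in{\cal K},\qquad\|\pi(g)v\|_*\leq B,\qquad
\|\pi(g^{-1})y\|_{n,p_3}\leq\|y\|_{n,p_2}\leq\|y\|_*\,.
\end{equation}
By Lemma~\ref{length}, there is $\ell=\ell_r$ such that $\{\ell<3\}\sub W$.
By Lemma~\ref{basic}\,(a), there are an identity neighbourhood
$U\sub\{\ell<\frac14\}$ and $q\in P(\g)$ such that
\begin{equation}\label{ellconj}
\ell(g\kappa(x)g^{-1})\leq q(x)\qquad\mbox{whenever $g\in U$ and $q(x)\leq1$.}
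\end{equation}
After increasing $q$, we may assume that the conclusion of
Proposition~\ref{random} holds for $U$ and~$q$. Define
\[
D:=\conv\{\pi(g)v\colon\ell(g)<2\}\qquad\mbox{and}\qquad
f_x(w):=\|\pi(\kappa(x))w-w\|_{n,p_3}
\]
for $q(x)\leq1$. The functions $f_x\colon\cH\to[0,\infty]$ are convex and weakly
lower semicontinuous, by Lemma~\ref{norms}\,(a). They are finite on~$D$,
by (\ref{transfer}) and~(\ref{ellconj}).
In the first two steps, we fix $m\in\N$ and write $h:=2^{-m}$ and $N:=4^m$.\\[2.4mm]
\emph{Step}~1. \emph{Let $x_1,\ldots,x_l\in\g$ with $q(x_j)\leq h$, and let
$\lambda_1,\ldots,\lambda_l\geq0$ have sum~$1$. Then there is $w\in D$ with
$\sum_j\lambda_jf_{x_j}(w)\leq20Bh$.}

Let $\xi$ be a random vector which equals $0$ with probability~$\frac12$, and
equals each of $x_j$ and $-x_j$ with probability $\lambda_j/4$
(probabilities being added if values coincide).
Let $\xi_1,\ldots,\xi_N$ be independent copies of~$\xi$, and put
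$S_k:=\kappa(\xi_1)\cdots\kappa(\xi_k)$, $S_0:=e$.
The law of $(\xi_i)$ does not change if we multiply the $\xi_i$ by independent
random signs. Hence Proposition~\ref{random} shows that
\begin{equation}\label{stay}
\PP(S_k\in U)\geq\tfrac12\qquad\mbox{for $0\leq k\leq N$.}
\end{equation}

Consider the cut-off function $\varphi:=\max\{0,1-\ell\}$. It satisfies
$|\varphi(ag)-\varphi(g)|\leq\ell(a)$ for all $a,g\in G$. By (\ref{transfer}),
$F(g):=\varphi(g)\pi(g)v$ defines a map $F\colon G\to{\cal K}$ with $\|F(g)\|_*\leq B$.
Put
\[
u_k(g):=\EE\,F(gS_{N-k})\in{\cal K}\qquad\mbox{for $0\leq k\leq N$.}
\]
All expectations here are finite sums. For $k<N$, we have
$u_k(g)=\EE\,u_{k+1}(g\kappa(\xi))$. So $(u_k(S_k))_{k=0}^N$ is a martingale in the
pre-Hilbert space~${\cal K}$, and its increments are orthogonal. With
\[
\sigma_k(g)^2:=\EE\,\|u_{k+1}(g\kappa(\xi))-u_k(g)\|_*^2\,,
\]
this gives $\sum_{k<N}\EE\,\sigma_k(S_k)^2\leq\EE\,\|F(S_N)\|_*^2\leq B^2$.
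Thus $\EE\,\sigma_k(S_k)^2\leq B^2h^2$ for some~$k$.
By (\ref{stay}), there is $g\in U$ with $\sigma_k(g)^2\leq2B^2h^2$.

Fix these $k$ and~$g$. Abbreviate $u:=u_{k+1}$, $S:=S_{N-k-1}$ and $s_j:=\kappa(x_j)$.
Since
\[
\sigma_k(g)^2\geq\tfrac12\|u(g)-u_k(g)\|_*^2
+\tfrac14\sum_j\lambda_j\|u(gs_j)-u_k(g)\|_*^2\,,
\]
we have $\sum_j\lambda_j\|u(gs_j)-u(g)\|_*^2\leq8\sigma_k(g)^2\leq16B^2h^2$. Hence
\begin{equation}\label{grad}
\sum_j\lambda_j\|u(gs_j)-u(g)\|_*\leq4Bh\,.
\end{equation}

Now put
\[
y:=\EE\big[\varphi(gS)\,\pi(S)v\big]\qquad\mbox{and}\qquad c:=\EE\,\varphi(gS)\,.
\]
If $S\in U$, then $\varphi(gS)\geq\frac12$. So $c\geq\frac14$, by (\ref{stay}).
If $\varphi(gS)\not=0$, then $\ell(S)<2$. Hence $w:=y/c$ lies in~$D$.
As $\pi(g)y=u(g)$, we have
\[
\pi(g)\big(\pi(s_j)y-y\big)=u(gs_j)-u(g)
+\EE\big[(\varphi(gS)-\varphi(gs_jS))\,\pi(gs_jS)v\big]\,.
\]
Note that $gs_jS=(gs_jg^{-1})gS$, where $\ell(gs_jg^{-1})\leq h$ by~(\ref{ellconj}).
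Thus $|\varphi(gS)-\varphi(gs_jS)|\leq h$, and this difference vanishes unless
$\ell(gs_jS)<2$. By (\ref{transfer}), the last expectation therefore lies
in~${\cal K}$ and has norm $\|.\|_*$ at most $Bh$.
Using the last inequality in (\ref{transfer}) and then (\ref{grad}), we obtain
\[
\sum_j\lambda_jf_{x_j}(w)\leq4\sum_j\lambda_j\|\pi(g)(\pi(s_j)y-y)\|_*\leq20Bh\,.
\]
\emph{Step}~2. \emph{Let $L:=21B$. There is $w_m\in\overline{D}$ such that
$f_x(w_m)\leq Lh$ for all $x\in\g$ with $q(x)\leq h$.}

As $\overline{D}$ is weakly compact and the $f_x$ are weakly lower semicontinuous,
it suffices to treat finitely many $x_1,\ldots,x_l$. The set
\[
\{t\in\R^l\colon(\exists w\in D)\,(\forall j)\;f_{x_j}(w)\leq t_j\}
\]
is convex and non-empty. Suppose that it is disjoint from the open convex set
$]{-\infty},Lh[^{\,l}$. A separating functional can be taken to have
non-negative coefficients~$\lambda_j$ with sum~$1$, and then
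$\sum_j\lambda_jf_{x_j}(w)\geq Lh$ for all $w\in D$. This contradicts Step~1.\\[2.4mm]
\emph{Step}~3. \emph{Let $w\in\overline{D}$ be the weak limit of a subsequence of
$(w_m)_{m\in\N}$. Then $w\in\cD^{n+1}$.}

All limits below are taken along this subsequence, with $h=2^{-m}$.
Let $q'$ correspond to~$q$ as in Lemma~\ref{basic}, and let $q'(x)\leq1$.
Then $\kappa(x)$ is a product of at most $q'(x)/h+1$ elements~$a$ with $[a]_q\leq h$.
Each of them satisfies $\|\pi(a)w_m-w_m\|\leq Lh$, by Step~2.
Since $\pi$ is unitary, it follows that
\[
\|\pi(\kappa(x))w_m-w_m\|\leq L(q'(x)+h)\,.
\]
Hence $\|\pi(\kappa(x))w-w\|\leq Lq'(x)$, and $w\in\cH^1$ by Lemma~\ref{C1}.

Next, let $q(x)<1$. For large~$m$, we have $[\exp(hx)]_q\leq h$. By Step~2,
\[
y_m:=h^{-1}\big(\pi(\exp(hx))w_m-w_m\big)
\]
then satisfies $\|y_m\|\leq\|y_m\|_{n,p_3}\leq L$. For $z$ in the domain of~$A_x$,
\[
\langle y_m,z\rangle=\big\langle w_m,\,h^{-1}(\pi(\exp(-hx))z-z)\big\rangle
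\;\longrightarrow\;-\langle w,A_xz\rangle=\langle A_xw,z\rangle\,.
\]
So $y_m\to d\pi(x)w$ weakly, and $\|d\pi(x)w\|_{n,p_3}\leq L$ by
Lemma~\ref{norms}\,(a). Thus $\|w\|_{n+1,p}<\infty$ for $p:=p_3+2q$.
As $\overline{D}\sub\cconv\,\pi(V)v$, the proof is complete.
\end{proof}
{\bf Proof of Theorem~B.}
Part (b) is the case $n=0$ of Proposition~\ref{gain}.

For (a), we construct vectors $v_n\in\cD^n$ and identity neighbourhoods~$V_n$ such
that the sets $C_n:=\cconv\,\pi(V_n)v_n$ decrease and $C_n\sub\cD^n$.
Start with $v_0:=v$ and $V_0:=V$. Given $v_n$ and~$V_n$, choose an identity
neighbourhood~$W$ with $WW\sub V_n$. Proposition~\ref{gain} provides
\[
v_{n+1}\in\cD^{n+1}\cap\cconv\,\pi(W)v_n\,.
\]
By Lemma~\ref{norms}\,(b), there are an identity neighbourhood $V_{n+1}\sub W$ and
$q\in P(\g)$ such that $\|.\|_{n+1,q}$ is bounded on $\pi(V_{n+1})v_{n+1}$.
Then $C_{n+1}\sub\cD^{n+1}$, by Lemma~\ref{norms}\,(a).
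Moreover, $C_{n+1}\sub\cconv\,\pi(WW)v_n\sub C_n$.

The sets $C_n$ are non-empty and weakly compact, so they have a common point.
It lies in $C_0=\cconv\,\pi(V)v$ and is smooth, by Lemma~\ref{norms}\,(c).
Finally, $C_0$ is contained in any given ball around~$v$ if $V$ is small enough.
Hence $\cH^\infty$ is dense.\fin

\section{Proof of Theorem~C}\label{secC}
Let $\Gamma$ be a countable dense subgroup of~$G$, and $\cA$ be a maximal abelian
von Neumann subalgebra of the commutant $\pi(\Gamma)'=\pi(G)'$.
We apply Mautner's theorem \cite[8.5.2]{Dix} to the group $C^*$-algebra of the
discrete group~$\Gamma$. It provides a standard measure space $(Z,\nu)$ and
decompositions
\[
\cH=\int_Z^\oplus\cH_z\,d\nu(z)\,,\qquad
\pi(\gamma)=\int_Z^\oplus\pi_z(\gamma)\,d\nu(z)\quad\mbox{for $\gamma\in\Gamma$,}
\]
such that $\cA$ is the algebra of diagonal operators and almost all $\pi_z$ are
irreducible unitary representations of~$\Gamma$.
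Our task is to extend them to~$G$.

For $y\in\cH$, define $|y|\in L^2(Z,\nu)$ by $|y|(z):=\|y(z)\|$.
For each $g\in G$, the unitary operator $\pi(g)$ commutes with all diagonal
projections. Therefore $|\pi(g)y|=|y|$ almost everywhere.
\begin{la}\label{major}
For each $v\in\cH^1$, there are $c\in L^2(Z,\nu)$ and $q\in P(\g)$ such that,
for each $x\in\g$ with $q(x)\leq1$,
\[
|\pi(\kappa(x))v-v|\leq q(x)\,c\qquad\mbox{almost everywhere.}
\]
\end{la}
\begin{proof}
For some $p\in P(\g)$, the map $x\mapsto d\pi(x)v$ induces a bounded operator
$\omega\colon\g_p\to\cH$. Choose an expansion (\ref{nuc}), with $|\phi_j|\leq p'$,
and put $c:=\sum_jc_j|\omega(e_j)|\in L^2(Z,\nu)$.
Then $|d\pi(x)v|\leq p'(x)c$ almost everywhere, for each $x\in\g$.
Let $q$ correspond to~$p'$ as in Lemma~\ref{basic}. If $q(x)\leq 1$, then the
integrand in (\ref{ftc}) takes its values in the closed convex set
$\{y\in\cH\colon|y|\leq q(x)c\}$. Hence the integral lies in this set too.
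\end{proof}
{\bf Proof of Theorem~C.}
By Theorem~B, there is a sequence $(v_i)_{i\in\N}$ in~$\cH^1$ which is dense
in~$\cH$. Let $c_i$ and $q_i$ correspond to~$v_i$ as in Lemma~\ref{major}.
After removing a null set from~$Z$, we may assume for all $z\in Z$ that $\pi_z$ is
irreducible, that the $v_i(z)$ span a dense subspace of~$\cH_z$,
that $c_i(z)<\infty$ for all~$i$, and that
\begin{equation}\label{fibre}
\|\pi_z(\gamma)v_i(z)-v_i(z)\|\leq c_i(z)\,[\gamma]_{q_i}
\end{equation}
for all $i\in\N$ and all $\gamma\in\Gamma$ with $[\gamma]_{q_i}<1$.
This is possible because $\Gamma$ is countable.

By (\ref{fibre}), the homomorphism $\pi_z\colon\Gamma\to U(\cH_z)$ is continuous
for the topology induced by~$G$ and the strong operator topology.
The group $U(\cH_z)$ is complete in its two-sided uniformity. So $\pi_z$ extends
to a continuous unitary representation of~$G$, which is irreducible.
By density, (\ref{fibre}) holds for all $\gamma\in G$ with $[\gamma]_{q_i}<1$.

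Let $g\in G$. Choose $\gamma_n\in\Gamma$ with $[g^{-1}\gamma_n]_{q_i}<1/n$ for all
$i\leq n$. Then $\pi_z(\gamma_n)\to\pi_z(g)$ strongly for each~$z$,
by~(\ref{fibre}). Thus $z\mapsto\pi_z(g)$ is a measurable field.
Moreover, $\pi(\gamma_n)\to\pi(g)$ strongly, by Lemma~\ref{major}.
Dominated convergence now gives $\pi(g)=\int_Z^\oplus\pi_z(g)\,d\nu(z)$.
Each $\pi_z$ is smooth, by Theorem~B.\fin\\[3mm]
Cyclic representations of a separable group act on separable Hilbert spaces.
Hence we obtain a substitute for the Gelfand--Raikov theorem.
\begin{cor}
Let $G$ be a separable regular Lie group modelled on a nuclear space.
If $g\in G$ acts non-trivially in some continuous unitary representation,
then it acts non-trivially in some smooth irreducible one.\fin
\end{cor}

\section{Proof of Theorem~D}\label{secD}
We use the following facts on operators between Banach spaces.
\begin{itemize}
\item[(i)]
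Every $(\frac43,1)$-summing operator is $(4,2)$-summing \cite[10.4]{DJT}.
\item[(ii)]
A composition of three $(4,2)$-summing operators is $2$-summing.
Indeed, the Weyl numbers~$x_k$ of each factor are $O(k^{-1/4})$, so those of the
composition are $O(k^{-3/4})$; and an operator with
$\sum_kk^{-1/2}x_k<\infty$ is $2$-summing (see \cite[Sections~2.4 and~2.7]{Pi2}).
\item[(iii)]
A composition of two $2$-summing operators is nuclear \cite[5.31]{DJT}.
\end{itemize}
For a seminorm $q$ and a linear functional~$\phi$, put
$\|\phi\|_q:=\sup_{q(x)\leq1}|\phi(x)|$.
\begin{la}\label{nonnuc}
If a locally convex space $E$ is not nuclear, then there is $p\in P(E)$ with the
following property. For each continuous seminorm $q\geq p$ and all $\ve,R>0$,
there are finitely many non-zero linear functionals~$\phi_j$ on~$E$ with
\[
\sum_j|\phi_j(x)|\leq\ve\,p(x)\;\;\mbox{for all $x\in E$}
\qquad\mbox{and}\qquad\sum_j\|\phi_j\|_q^{4/3}\geq R\,.
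\]
\end{la}
\begin{proof}
Otherwise, for each~$p$ there is $q\geq p$ such that the canonical map
$(E_p)'\to(E_q)'$ is $(\frac43,1)$-summing. Composing six such maps and using
(i)--(iii), we can arrange that it is nuclear. Its adjoint is then nuclear too,
whence the restriction $E_q\to E_p$ of the adjoint is absolutely summing.
As $p$ was arbitrary, $E$ is nuclear (see \cite[Section~4.1]{Pi1}).
\end{proof}
{\bf Proof of Theorem~D.}
By Theorem~B, (a) implies~(b). As $(E,+)$ is a regular Lie group, (b) implies~(c).

Assume that $E$ is not nuclear, and take $p$ as in Lemma~\ref{nonnuc}.
Choose continuous seminorms $p\leq q_1\leq q_2\leq\cdots$ such that each
$q\in P(E)$ satisfies $q\leq q_k$ for large~$k$. For each $k\in\N$, choose a finite
family $(\phi_{k,j})_{j\in J_k}$ of non-zero functionals with
\[
\sum_{j\in J_k}|\phi_{k,j}(x)|\leq2^{-k}p(x)\qquad\mbox{and}\qquad
R_k:=\sum_{j\in J_k}\|\phi_{k,j}\|_{q_k}^{4/3}\geq k\,.
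\]
Give $j\in J_k$ the probability $m_{k,j}:=\|\phi_{k,j}\|_{q_k}^{4/3}/R_k$, and put
$\psi_{k,j}:=\phi_{k,j}/m_{k,j}$. Then
\begin{equation}\label{big}
m_{k,j}\,\|\psi_{k,j}\|_{q_k}^4=R_k^3\geq k^3\,.
\end{equation}
Equip $Y:=\prod_kJ_k$ with the product measure~$\PP$, and put
$(T_kx)(y):=\psi_{k,y_k}(x)$. Then $\|T_kx\|_{L^1}\leq2^{-k}p(x)$.
So $T:=\sum_kT_k$ is a continuous linear map $E\to L^1(Y,\R)$, and
$\pi(x)v:=e^{iTx}v$ defines a continuous unitary representation of $(E,+)$
on $L^2(Y)$.

Suppose that $v\not=0$ is a $C^2$-vector. The second derivative of its orbit map
at~$0$, in the direction $(x,x)$, is $-(Tx)^2v$. Hence
$\|(Tx)^2v\|_{L^2}\leq q(x)^2$ for some $q\in P(E)$.
Choose $\beta>0$ such that $A:=\{|v|\geq\beta\}$ has measure $\geq\beta$.
For large~$k$, we then have
\begin{equation}\label{upper}
\int_A|Tx|^4\,d\PP\leq\beta^{-2}\qquad\mbox{whenever $q_k(x)\leq1$.}
\end{equation}
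Choose $j\in J_k$ with $\PP(A\mid y_k=j)\geq\beta$, and put $a:=\|\psi_{k,j}\|_{q_k}$.
By (\ref{big}), $a\geq8/\beta$ if $k$ is large.
Choose $x$ with $q_k(x)\leq1$ and $|\psi_{k,j}(x)|\geq a/2$.
The function $Tx-T_kx$ is independent of~$y_k$ and has $L^1$-norm $\leq1$.
Given $y_k=j$, its modulus therefore exceeds $2/\beta$ with probability at most
$\beta/2$. Consequently, $|Tx|\geq a/4$ on a subset of~$A$ of measure at least
$m_{k,j}\beta/2$. By (\ref{big}), $\int_A|Tx|^4\,d\PP\geq\beta k^3/512$.
For large~$k$, this contradicts (\ref{upper}). So (c) fails.\fin
\begin{example}
For hilbertian~$\g$, Theorem~C can fail as well. As in \cite{BaN}, let
$E:=L^2([0,1],\R)$ act on $L^2[0,1]$ via $\pi(x)v:=e^{2\pi ix}v$.
This representation is trivial on the subgroup $\Lambda$ of integer-valued
functions, which is separable, spans a dense subspace of~$E$, and is connected
by the paths $t\mapsto1_{[0,t]}x$. In a decomposition into continuous
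characters, almost all of them would be trivial on~$\Lambda$, and hence on~$E$.
But the representation is non-trivial.
\end{example}

\section{Projective representations}\label{secproj}
We identify the projective space of a Hilbert space~$\cH$ with the set of
orthogonal projections of rank one, inside the Hilbert space $B_2(\cH)$ of
Hilbert--Schmidt operators. A homomorphism $G\to PU(\cH)$ is a
\emph{continuous projective unitary representation} if its orbit maps in the
projective space are continuous. It is \emph{smooth} if the points with a smooth
orbit map are dense (see \cite{JaN}).
\begin{cor}\label{proj}
Every continuous projective unitary representation of a regular Lie group
modelled on a nuclear space is smooth.
\end{cor}
\begin{proof}
Conjugation defines a unitary representation of~$G$ on $B_2(\cH)$.
It is continuous, as the projections of rank one span a dense subspace.
Let $O\sub B_2(\cH)$ be the open, invariant set of operators whose spectrum
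misses the circle $|\zeta-1|=\frac12$. The Riesz projection
\[
R(T):=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}(\zeta-T)^{-1}d\zeta
=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}\zeta^{-1}\,T(\zeta-T)^{-1}d\zeta
\]
defines an equivariant holomorphic map $R\colon O\to B_2(\cH)$.

Let $P$ be an orthogonal projection of rank one. Then $P\in O$ and $R(P)=P$.
By Theorem~B, there are smooth vectors~$T$ arbitrarily close to~$P$
in the closed convex hull of its orbit. These are self-adjoint.
Hence $R(T)$ is an orthogonal projection close to~$P$, and so has rank one.
By equivariance, its orbit map is smooth as a map to $B_2(\cH)$.
It is then also smooth as a map to the projective space, whose standard charts
are given by $Q\mapsto Qv/\langle Qv,v\rangle-v$, for unit vectors~$v$.
\end{proof}
Janssens and Neeb \cite{JaN} showed that a smooth projective unitary representation
of a connected Lie group lifts to a smooth unitary representation of a central Lie
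group extension by the circle. By Corollary~\ref{proj}, continuity alone suffices
for this if the group is regular and modelled on a nuclear space.

\end{document}
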